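\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{thmA}{Theorem A}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Zh}{\widehat{\mathbb Z}}
\newcommand{\mc}{\mathcal}
\newcommand{\e}{\varepsilon}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\law}{\operatorname{law}}
\newcommand{\edv}{\,\|\,}

\begin{document}

\title{On Elliott's conjecture for unbounded multiplicative functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

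\begin{abstract}
Let $f_1,f_2:\N\to\C$ be multiplicative functions of bounded mean square, with $\sum_k|f_j(p^k)|^2p^{-k}<\infty$ for each prime $p$. We show that if $f_1$ is non-pretentious, then for distinct shifts $h_1,h_2$ the correlation
$$\frac1x\sum_{n\le x}f_1(n+h_1)f_2(n+h_2)$$
tends to $0$ along a set of full upper logarithmic density. No further bound on the values is assumed, and the functions may be supported on only $O(\log x)$ integers up to $x$. The main new ingredient is that two non-negative multiplicative functions of bounded mean, with convergent Euler factors, become asymptotically disjoint after a shift unless both are close to $1$ at almost all primes. We derive this from a rigidity theorem for measures on the profinite integers, proved by a sum--product argument. Further consequences include:
\begin{itemize}
\item A reduction of Elliott's conjecture of every order, for functions with bounded H\"older moments, to the case of functions bounded by $1$.
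\item A proof that, in a wide class of sparse multiplicative semigroups, almost no element $n$ has $n+h$ in the semigroup.
\end{itemize}
\end{abstract}

\maketitle

\section{Introduction}

Given multiplicative functions $f_1,\ldots,f_k:\N\to\C$ and distinct $h_1,\ldots,h_k\in\N$, consider the averages
\begin{equation}\label{eq:corr}
\frac1x\sum_{n\le x}f_1(n+h_1)\cdots f_k(n+h_k).
\end{equation}
Elliott's conjecture~\cite{Ell94}, as corrected in~\cite{MRT}, predicts that for functions with values in the closed unit disc $\D$ these averages are small unless every $f_j$ resembles a twisted Dirichlet character. For $k=1$ this is Hal\'asz's theorem. The theory of mean values was extended long ago from bounded functions to functions that are merely bounded on average; see Elliott~\cite{Ell80} and Indlekofer~\cite{Ind}. The aim of this paper is to make the same extension for correlations.

\begin{definition}[The class $\mc M^\alpha$]
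For $\alpha\ge1$, let $\mc M^\alpha$ be the set of multiplicative $f:\N\to\C$ such that
\begin{equation}\label{eq:class}
\sum_{n\le x}|f(n)|^\alpha\ll x\qquad\text{and}\qquad \sum_{k\ge0}\frac{|f(p^k)|^\alpha}{p^k}<\infty\quad\text{for each prime }p.
\end{equation}
\end{definition}

No uniformity in $p$ is required. For completely multiplicative $f$ the second condition says that $|f(p)|^\alpha<p$, while the first already forces $|f(p)|^\alpha\le p$.

\begin{definition}[Non-pretentious functions]\label{def:pret}
Put
$$\D_*(f,g;x):=\Big(\sum_{p\le x}\frac{\min(1,|f(p)-g(p)|^2)}{p}\Big)^{1/2}.$$
A multiplicative $f:\N\to\C$ is \emph{non-pretentious} if $\D_*(f,\chi(n)n^{it};\infty)=\infty$ for all Dirichlet characters $\chi$ and all real $t$. It is \emph{uniformly non-pretentious} if $\inf_{|t|\le x}\D_*(f,\chi(n)n^{it};x)\to\infty$ for every $\chi$.
\end{definition}

For unimodular $f$ these are the usual notions, defined with the distance $\D(f,g;x)$ of Granville and Soundararajan. For $f:\N\to\D$ they imply the usual notions, and can differ from them only in the trivial case where $|f|$ has mean value $0$.

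Following Tao's work on logarithmic averages~\cite{Tao}, the two-point problem for bounded functions is now well understood.

\begin{thmA}
Let $f_1,f_2:\N\to\D$ be multiplicative and let $k=2$.
\begin{enumerate}
\item \textup{(Klurman, Mangerel and Ter\"av\"ainen~\cite[Theorem 1.2]{KMT})} If $f_1$ is non-pretentious, then \eqref{eq:corr} tends to $0$ along a set of upper logarithmic density $1$.
\item \textup{(OpenAI~\cite[Theorem 1.2]{OAI})} If $f_1$ is uniformly non-pretentious, then \eqref{eq:corr} tends to $0$ as $x\to\infty$.
\end{enumerate}
\end{thmA}

Part (2) had been proved along a set of logarithmic density $1$ by Tao and Ter\"av\"ainen~\cite{TT}.

The results for unbounded functions that we are aware of need more than a mean square bound. The sieve bounds of Nair and Tenenbaum~\cite{NT} require a majorant of divisor type, and the recent work of Walsh~\cite{Wal} and Hughes~\cite{Hug} also concerns functions with such a majorant. Holowinsky~\cite{Hol} uses higher moments of Hecke eigenvalues. Jiang and L\"u~\cite{JL1,JL2} work with a second moment hypothesis on one factor, but the other factor is the divisor function or comes from a cusp form on $\mathrm{GL}_2$.

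A general element of $\mc M^2$ has no such structure. For example, take primes $p_j=2^{2^j}(1+O(2^{-j}))$, put $f(p_j)=\sqrt{p_j}$, and let $f$ vanish at all other prime powers. Then $\sum_{n\le x}|f(n)|^2\asymp x$, although only $O(\log x)$ terms are non-zero. Our first main result covers the whole class.

\begin{theorem}[Two-point Elliott conjecture for functions of bounded mean square]\label{thm:main}
Let $f_1,f_2\in\mc M^2$, with $f_1$ non-pretentious.
\begin{enumerate}
\item There is a set $\mc X\subset\N$ with $\delta^+_{\log}(\mc X)=1$ such that, for all distinct $h_1,h_2\in\N$,
$$\lim_{\substack{x\to\infty\\x\in\mc X}}\frac1x\sum_{n\le x}f_1(n+h_1)f_2(n+h_2)=0.$$
\item If $f_1$ is uniformly non-pretentious, one can take $\delta_{\log}(\mc X)=1$. If in addition $|f_1|^2$ and $|f_2|^2$ have mean values in every residue class, one can take $\mc X=\N$.
\end{enumerate}
\end{theorem}

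The upper density in part (1) cannot be replaced by a density, even for bounded functions~\cite[Proposition 1.3]{KMT}. In contrast with Theorem A(2), exceptional scales also cannot be avoided in part (2) without some extra hypothesis.

\begin{proposition}\label{prop:example}
There are uniformly non-pretentious $f_1,f_2\in\mc M^2$ and distinct $h_1,h_2$ for which \eqref{eq:corr} is at least $1$ for infinitely many $x$.
\end{proposition}

\subsection{Further main results}

Theorem~\ref{thm:main} rests on a statement about non-negative functions.

\begin{definition}[Tame functions]
A multiplicative $F:\N\to[0,\infty)$ is \emph{tame} if
$$\sum_p\frac{(\sqrt{F(p)}-1)^2}{p}+\sum_p\sum_{k\ge2}\frac{F(p^k)}{p^k}<\infty.$$
\end{definition}

\begin{theorem}[Disjointness of shifted multiplicative functions]\label{thm:disjoint}
Let $F,G\in\mc M^1$ be non-negative and not both tame, and let $h\in\N$. Then
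$$\sum_{n\le x}\frac{\min(F(n),G(n+h))}{n}=o(\log x).$$
If $F$ and $G$ have mean values in every residue class, then $\sum_{n\le x}\min(F(n),G(n+h))=o(x)$.
\end{theorem}

This applies to correlations of any order. It shows that, at the critical exponents of H\"older's inequality, unbounded functions create no new obstruction to Elliott's conjecture at almost all scales.

\begin{theorem}[Higher order correlations]\label{thm:higher}
Let $k\ge2$, let $\alpha_1,\ldots,\alpha_k\in(1,\infty)$ satisfy $\sum_j1/\alpha_j=1$, and let $f_j\in\mc M^{\alpha_j}$.
\begin{enumerate}
\item If some $|f_j|^{\alpha_j}$ is not tame, then there is a set $\mc X$ with $\delta_{\log}(\mc X)=1$ along which
$$\frac1x\sum_{n\le x}|f_1(n+h_1)\cdots f_k(n+h_k)|\to0$$
for all distinct $h_1,\ldots,h_k\in\N$.
\item Suppose that every $|f_j|^{\alpha_j}$ is tame and that $f_1$ is uniformly non-pretentious. Assume the corrected Elliott conjecture for $k$ factors, namely that \eqref{eq:corr} tends to $0$ for $\D$-valued multiplicative functions the first of which is uniformly non-pretentious. Then \eqref{eq:corr} tends to $0$ for $f_1,\ldots,f_k$.
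\end{enumerate}
\end{theorem}

These results have several limits. We prove no new case of Elliott's conjecture for bounded functions, and we obtain no rate of convergence. We do not know whether the second condition in \eqref{eq:class} can be dropped. The endpoint $(\alpha_1,\alpha_2)=(1,\infty)$ is a problem of a different kind: taking $f_1(n)=\sqrt n$ on the squares and $0$ elsewhere, it contains the problem of cancellation in the Liouville function at $m^2+1$.

\section{Applications}

\subsection{Neighbours in sparse multiplicative semigroups}

Let $S$ be the set of positive integers all of whose prime factors lie in a set $\mc P$. If $\mc P$ is finite, then $n,n+h\in S$ has finitely many solutions, by the theory of $S$-unit equations. If $\mc P$ has positive density in the primes, the number of solutions can be bounded with a sieve. (See \cite{EH,GHS} for related questions on the additive structure of such sets.) The next theorem treats sets between these extremes, with no information on the distribution of $\mc P$ in residue classes.

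\begin{theorem}[Almost all elements are isolated]\label{thm:semigroup}
Suppose that $\sum_{p\notin\mc P}1/p=\infty$, that $\sum_{n\in S}n^{-s}$ has abscissa of convergence $\alpha>0$, and that
\begin{equation}\label{eq:semigroup}
\limsup_{y\to\infty}\sum_{p\in\mc P,\ y<p\le y^2}p^{-\alpha}>0.
\end{equation}
Then for every $h\in\N$,
$$\sum_{n\in S,\ n+h\in S}n^{-\sigma}=o\Big(\sum_{n\in S}n^{-\sigma}\Big)\qquad(\sigma\to\alpha^+).$$
\end{theorem}

The hypotheses hold for every set of primes with $|\mc P\cap[1,x]|\asymp x^\alpha/\log x$ and $0<\alpha<1$. Some divergence condition is needed, since if $\sum_{p\in\mc P}p^{-\alpha}<\infty$ then a single solution violates the conclusion.

\subsection{Exponential sums with multiplicative coefficients}

\begin{corollary}[Equidistribution of mass]\label{cor:exp}
Let $f\in\mc M^2$ be non-pretentious, with $\sum_{n\le x}|f(n)|^2\gg x$. Then along a set of $x$ of upper logarithmic density $1$, the probability measures
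$$\Big(\sum_{n\le x}|f(n)|^2\Big)^{-1}\Big|\sum_{n\le x}f(n)e^{2\pi in\theta}\Big|^2d\theta$$
converge weakly to Lebesgue measure on $\mathbb R/\Z$.
\end{corollary}

\subsection{Organization of the paper}

A non-negative multiplicative function gives rise to a measure on the profinite integers $\Zh$. This measure is almost invariant under multiplication by a random large prime power. If two such measures overlap after a shift, then on a suitable residue class we obtain a single measure that is almost invariant under dilations about two different points. This is set up in Section~\ref{sec:euler}.

Dilations about different points do not commute, and we exploit this twice. In Section~\ref{sec:heavy}, a sum--product argument shows that most of the relevant prime powers carry polynomially small weight. In Section~\ref{sec:rigid}, the larger sieve then shows that the associated random walk equidistributes modulo many primes, which determines the measures.

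Theorems~\ref{thm:disjoint} and~\ref{thm:semigroup} are deduced in Section~\ref{sec:disjoint}, and the results on correlations in Section~\ref{sec:corr}. Theorem A(2) is used only for part (2) of Theorem~\ref{thm:main}.

\section{Notation and some preliminaries}

\subsection{Notation}

The letters $p,\ell$ denote primes and $P$ denotes a prime power. We write $\delta_{\log}$ and $\delta_{\log}^+$ for logarithmic and upper logarithmic density, and $\E^{\log}_{N\le x}$ for the average with weights $1/N$. For $x\in\Zh=\prod_p\Z_p$ we write $p^k\edv x$ if $v_p(x)=k$.

If $\mu$ is a probability measure on $\Zh$, then $\mu+h$ is its translate by $h$, and $\mu_C$ is $\mu$ conditioned on the set $C$. We put $\|\mu-\nu\|_{\TV}=\sup_E|\mu(E)-\nu(E)|$. For a function $\psi$ on $\Z/m\Z$ we put $\|\psi\|^2=\sum_x|\psi(x)|^2$. For a random element $a$ of $\Zh$, with independent copy $a'$, the \emph{collision probability} is
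$$\kappa_a(m):=\PP(a\equiv a'\bmod m)=\|\law(a\bmod m)\|^2.$$

\subsection{Correlations of bounded functions}

We need Theorem A(1) with a choice of scales that is unaffected by changes at finitely many primes.

\begin{lemma}\label{le:KMT}
Let $g:\N\to\D$ be multiplicative and non-pretentious. There is a sequence $x_j\to\infty$ with the following property. If $g_1,g_2:\N\to\D$ are multiplicative, $g_1(p)=g(p)$ for all large $p$, and $h_1\ne h_2$, then
$$\E^{\log}_{N\le x_j}\Big|\frac1N\sum_{n\le N}g_1(n+h_1)g_2(n+h_2)\Big|\to0.$$
\end{lemma}

\begin{proof}
Let $\Delta(g;A,x)$ be the infimum of $\D(g,\chi(n)n^{it};x)$ over $|t|\le Ax$ and characters of modulus at most $A$. By \cite[Lemma 5.3]{KMT}, applied with a constant bound, $g$ is pretentious if $\Delta(g;A,x)$ is bounded in $x$ for some $A$. So we can choose $x_j\to\infty$ with $\Delta(g;j,x_j)\ge2j$, and then $\Delta(g_1;j,x_j)\ge j$ for large $j$. By \cite[Theorem 7.1]{KMT}, the stated limit holds along any sequence on which $\Delta(g_1;A(x),x)\ge A(x)$ for some function $A(x)\to\infty$.
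\end{proof}

\subsection{The larger sieve}

The following is a form of Gallagher's argument~\cite{Gal}.

\begin{lemma}\label{le:sieve}
Let $(n,u)$ be a random pair, with $n\in[1,Y]$ an integer and $u\in\Zh^\times$. Suppose that $u$ takes at most $L$ values and that each value of the pair has probability at most $\vartheta$. Let $\mc D$ be a set of moduli, at most $D$ of which divide any given integer in $[1,Y]$. Then $a=n/u$ satisfies
$$\kappa_a(m)\le L\vartheta+\rho(m)\quad(m\in\mc D),\qquad\text{where }\rho\ge0\text{ and }\sum_{m\in\mc D}\rho(m)\le D.$$
\end{lemma}

\begin{proof}
Let $n'$ be a copy of $n$ that is conditionally independent given $u$. By convexity of $\|\cdot\|^2$ we have $\kappa_a(m)\le\PP(n\equiv n'\bmod m)$. The event $n=n'$ has probability at most $L\vartheta$. Take $\rho(m)=\PP(n\ne n',\ m\mid n-n')$.
\end{proof}

\section{Euler measures}\label{sec:euler}

\begin{definition}
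A \emph{weight} is a bounded multiplicative function $w\ge0$ such that $Z_p:=\sum_{k\ge0}w(p^k)$ is finite for each $p$ and $\prod_pZ_p=\infty$. A probability measure $\mu$ on $\Zh$ is an \emph{Euler measure} with weight $w$ if, for every prime power $P=p^k$,
\begin{equation}\label{eq:euler}
\mu(p\nmid x)=1/Z_p\qquad\text{and}\qquad\mu(PE)=w(P)\mu(E)\quad\text{for all Borel }E\subset\{x:p\nmid x\}.
\end{equation}
\end{definition}

Under such a measure the valuations $v_p(x)$ are finite and independent, with $\mu(p^k\edv x)=w(p^k)/Z_p$. Haar measure is an Euler measure with $w(n)=1/n$. (For $w(n)=n^{-\beta}$, the scaling relation is familiar from the work of Bost and Connes~\cite{BC}.) The \emph{weight of a set} of prime powers is the sum of $w$ over it.

Throughout Sections~\ref{sec:euler}--\ref{sec:rigid} we make the following assumption.
\begin{quote}
(H) $\mu$ and $\nu$ are Euler measures with weights $w$ and $w'$, $h$ is a non-zero integer, and $\mu+h$ and $\nu$ are not mutually singular.
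\end{quote}
We write $Z_p'$ for the local factors of $w'$. Since (H) is symmetric under $(\mu,\nu,h)\mapsto(\nu,\mu,-h)$, each statement below also holds with the roles of the two measures exchanged.

\begin{lemma}\label{le:Zp}
We have $Z_p\to1$ as $p\to\infty$. Consequently $\sup_p\sum_{k:\,p^k>y}w(p^k)\to0$ as $y\to\infty$.
\end{lemma}

\begin{proof}
Fix $z$ and $D$, and write $x=dx_0$, where $d$ is a $z$-smooth positive integer and $x_0$ has no prime factor up to $z$. For $p>\max(D,|h|)$ the classes $h/d\bmod p$ with $d\le D$ are distinct. Hence \eqref{eq:euler} gives
$$\nu(x\equiv h\bmod p)\le\nu(d>D)+(\sup w')\prod_{\ell\le z}1/Z'_\ell.$$
Choosing $z$ and then $D$ large, we see that $\nu(x\equiv h\bmod p)\to0$.

Suppose that $\mu(p\mid x)=1-1/Z_p$ is bounded below on an infinite set of primes. Pass to an infinite subset on which $\sum_p\nu(x\equiv h\bmod p)<\infty$. By the two Borel--Cantelli lemmas, the event that $x\equiv h\bmod p$ for infinitely many of these primes has measure $1$ for $\mu+h$ and measure $0$ for $\nu$. This contradicts (H).
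\end{proof}

Let $H_\mu$ be the group of $u\in\Zh^\times$ such that multiplication by $u$ preserves $\mu$. Given a modulus $Q$, choose one element of $H_\mu$ in each residue class modulo $Q$ that meets $H_\mu$, taking $1$ in the class of $1$. Call $P$ \emph{admissible} if it lies in such a class, and let $u_P$ be the chosen element of its class.

Let $\mc S$ be a finite set of admissible prime powers, of weight $V>0$. Its \emph{multiplier} is the random element $a=P/u_P$ of $\Zh$, where $P\in\mc S$ is chosen with probability $w(P)/V$. Note that $a\equiv1\bmod Q$. The next lemma is a version of the Tur\'an--Kubilius inequality.

\begin{lemma}\label{le:mult}
Let $C$ be a class modulo $Q$ with $\mu(C)>0$, and let $X\sim\mu_C$ be independent of $a$. Put $N(x)=|\{P\in\mc S:P\edv x\}|$ and $\gamma=\max_{p^k\in\mc S}\mu(p\mid x)/\mu(C)$. Then
$$\law(aX)\ge\frac NV\mu_C,\qquad\int\frac NV\,d\mu_C\ge1-\gamma,\qquad\int\frac{N^2}{V^2}\,d\mu_C\le1+\frac1V.$$
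In particular, $\int(N/V-1)^2d\mu_C\le1/V+2\gamma$ and $\|\law(aX)-\mu_C\|_{\TV}\le(1/V+2\gamma)^{1/2}$.
\end{lemma}

\begin{proof}
Given $P$, the element $X/u_P$ has law $\mu$ conditioned on the class $P^{-1}C$ modulo $Q$, and this class has measure $\mu(C)$. So for $E\subset C\cap\{P\edv x\}$, the event that $P$ is chosen and $aX\in E$ has probability
$$\frac{w(P)}V\cdot\frac{\mu(P^{-1}E)}{\mu(C)}=\frac{\mu_C(E)}{V}.$$
Summing over $P$ proves the first claim.

By \eqref{eq:euler}, $\mu(C\cap\{P\edv x\})=w(P)\mu(P^{-1}C\cap\{p\nmid x\})$. Hence $(1-\gamma)w(P)\le\mu_C(P\edv x)\le w(P)$. In the same way, $\mu_C(P\edv x,\ P'\edv x)\le w(P)w(P')$ for $P\ne P'$. These bounds give the two moment estimates. Finally, the total variation distance is at most $\int(1-N/V)^+d\mu_C$.
\end{proof}

\begin{lemma}\label{le:sym}
\begin{enumerate}
\item If $u\in\Zh^\times$ and $\sum_{P\equiv u\bmod Q}w(P)=\infty$ for every $Q$, then $u\in H_\mu$.
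\item For each $Q$, the inadmissible prime powers have finite total weight.
\item Let $C$ be a class modulo $Q$ with $\mu(C)>0$, and let $\e>0$. There is a random integer $a^*>1$, taking finitely many values, such that $\|\law(a^*X)-\mu_C\|_{\TV}\le\e$ for $X\sim\mu_C$ independent of $a^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that the prime powers in some class modulo $Q$ have infinite weight. The powers of any one prime have finite weight, so the class is reduced. For the same reason it contains finite sets of arbitrarily large weight that involve only arbitrarily large primes. By Lemma~\ref{le:Zp} and Lemma~\ref{le:mult} with modulus $1$, there is thus a finitely supported random $P$ in the class for which $\law(PX)$ is arbitrarily close to $\mu$ when $X\sim\mu$.

Testing this on sets of period $Q$ proves (1). For (2), a class of infinite weight contains a nested sequence of classes of infinite weight with moduli $Q\cdot j!$. Their intersection is a unit, which lies in $H_\mu$ by (1).

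For (3), a class of infinite weight exists because $\prod_pZ_p=\infty$. Let $a^*$ be the product of $\varphi(Q)$ independent copies of a random $P$ as above. Then $a^*\equiv1\bmod Q$, and we can arrange that multiplication by $a^*$ changes $\mu$ by at most $\e\mu(C)$ in total variation. Now restrict to $C$.
\end{proof}

\begin{lemma}\label{le:local}
For every $\e>0$ there is a residue class $C$, of positive measure for both $\mu+h$ and $\nu$, such that $\|(\mu+h)_C-\nu_C\|_{\TV}\le\e$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the sum of the two measures, and let $\phi=d\nu/d\sigma$. By (H), the set where $0<\phi<1$ has positive $\sigma$-measure. By martingale convergence, it contains a point $t$ such that the $\sigma$-average of $|\phi-\phi(t)|$ over the class $C$ of $t$ modulo $j!$ tends to $0$ as $j\to\infty$. Both conditioned measures are then within $o(1)$ of $\sigma_C$.
\end{proof}

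\subsection{Random steps}\label{sec:steps}

Fix $\e>0$, let $C$ be given by Lemma~\ref{le:local}, let $Q$ be its modulus, and put $\lambda=\nu_C$. In what follows $y\to\infty$ with these data fixed.

Call $p^k>y$ \emph{usable} for $\mu$ if it is admissible and $p>p_0(y)$, and similarly for $\nu$. By Lemma~\ref{le:sym}(2), we can let $p_0(y)\to\infty$ so slowly that the unusable prime powers above $y$ have weight $o(1)$.

If $a$ is the multiplier of a set usable for $\mu$, the random map $t\mapsto a(t-h)+h$ is a \emph{$\mu$-step}. If $b$ is the multiplier of a set usable for $\nu$, the map $t\mapsto bt$ is a \emph{$\nu$-step}. Steps are always independent of each other and of the starting point.

Let $g$ be a step of either kind, coming from a set of weight $V$, and let $X\sim\lambda$. Lemmas~\ref{le:Zp}, \ref{le:mult} and~\ref{le:local} give
\begin{align}
\|\law(gX)-\lambda\|_{\TV}&\le V^{-1/2}+2\e+o(1),\label{eq:tv}\\
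\PP(gX\in E)&\le R\lambda(E)+\frac{1+1/V}{R}+(R+1)\e+o(1),\label{eq:dom}
\end{align}
for any fixed $R\ge1$, uniformly in $E$. For \eqref{eq:dom}, split the measure $(N/V)\mu_C$ according to whether $N/V\le R$. Moreover, if $\mc S$ is usable for $\nu$ and has weight $V$, then by Chebyshev's inequality
\begin{equation}\label{eq:hit}
\lambda(P\edv t\text{ for some }P\in\mc S)\ge1-1/V-o(1).
\end{equation}

\section{Ruling out heavy prime powers}\label{sec:heavy}

We shall use two conditions on the pair of weights.
\begin{quote}
(F) There is $C_0$ such that, for every $V\ge1$, there are arbitrarily large $y$ for which the prime powers in $(y,y^{\exp(C_0V)}]$ have weight at least $V$ for both $w$ and $w'$.

\smallskip
\noindent(L) There are $A,\eta,v>0$ and arbitrarily large $y$ such that, for both $w$ and $w'$, the prime powers in $(y,y^A]$ of individual weight at most $y^{-\eta}$ have total weight at least $v$.
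\end{quote}

\begin{proposition}\label{prop:heavy}
Under \textup{(H)}, condition \textup{(F)} implies condition \textup{(L)}.
\end{proposition}

The passage from slow decay of an $\ell^2$ norm to approximate invariance, used in Step 3 below, is in the spirit of Bourgain and Gamburd~\cite{BG}. Step 4 adapts to prime power moduli the ratio set argument from the sum--product theorem in prime fields~\cite{BKT,GK}.

\begin{proof}
Define, in this order,
$$V_0=10^4,\qquad A_0=\exp(10C_0V_0),\qquad K_0=2A_0+1,\qquad r=\lceil10^5\log(100V_0^2K_0^2)\rceil.$$
Choose a multiple $V$ of $5V_0$ and $\e>0$ such that $(2r+2)((V/2)^{-1/2}+3\e)\le1/10$, and put $A=\exp(2C_0V)$. Adopt the setting of Section~\ref{sec:steps} for this $\e$. Let $y\to\infty$ through values for which $(y,y^A]$ has weight at least $2V$ for both weights. Implied constants may depend on everything except $y$ and the objects chosen in terms of $y$.

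\medskip
\textbf{Step 1: choice of moduli and multipliers.}
Divide $(y,y^A]$ into $V/(5V_0)$ windows of the form $(z,z^{A_0}]$. A \emph{block} is the set of usable powers of one prime in one window. By Lemma~\ref{le:Zp}, all blocks have weight $o(1)$.

For each of $w,w'$, take blocks of positive weight with total weight $2V+o(1)$. Sort them by weight, and split them into a light half and a heavy half, each of weight $V+o(1)$. Let $\tau$ be the largest weight of a block in either light half. It suffices to show that $\tau\ll y^{-1/8}$. By symmetry we may assume that $\tau$ is attained for $w'$. Then every heavy block for $w'$ has weight at least $\tau$.

Some window $(z,z^{A_0}]$ contains heavy blocks for $w'$ of total weight at least $5V_0+o(1)$. These blocks belong to distinct primes. Let $\mc N$ be the union of the lightest of them, of total weight $V_0+o(1)$. From the others, select blocks of total weight $4V_0+o(1)$.

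Colour the primes red or blue at random. By the law of large numbers, some colouring splits this selection and both light halves into parts of asymptotically equal weight. Let $\mc S$ and $\mc S'$ be the blue parts of the light halves for $w$ and $w'$, so that each has weight $V/2+o(1)$. Let $\mc K$ be the set of least elements of the red selected blocks, and for $M\in\mc K$ let $W(M)$ be the weight of its block. The moduli in $\mc K$ are pairwise coprime, and coprime to all elements of $\mc N$, $\mc S$ and $\mc S'$. They satisfy $\sum_MW(M)=2V_0+o(1)$.

Let $a$ and $b$ be the multipliers of $\mc S$ and $\mc S'$. Let $c$ be the product of two independent multipliers of $\mc N$. For $M=p^k$ put $M^\flat=p^{\lceil k/6\rceil}$. We claim that
\begin{equation}\label{eq:coll}
\kappa_c(M)\le K_0W(M),\qquad\kappa_a(M^\flat)\ll W(M),\qquad\kappa_b(M^\flat)\ll W(M),
\end{equation}
after removing from $\mc K$ moduli of total weight at most $3$.

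For $c$, apply Lemma~\ref{le:sieve} with $Y=z^{2A_0}$ and $D=2A_0$. Here $L\vartheta\ll W(M)^2=o(W(M))$, and the moduli with $\rho(M)>DW(M)$ have total weight at most $1$. For $a$ and $b$, apply the lemma to the moduli $M^\flat$ with $Y=y^A$ and $D=6A$, noting that $L\vartheta\ll\tau\le W(M)$. This proves the claim. It is important that $K_0$ does not depend on $V$ or $Q$.

\medskip
\textbf{Step 2: a walk whose norm decays slowly.}
Let $a^*$ be given by Lemma~\ref{le:sym}(3) for the class $C-h$. Starting from $X\sim\lambda$, apply in turn:
\begin{itemize}
\item two $\nu$-steps from $\mc N$ and one $\mu$-step from $\mc S$, arriving at $X_0$;
\item $2r$ steps, alternately a $\mu$-step from $\mc S$ and a $\nu$-step from $\mc S'$, arriving at $X_1,\ldots,X_{2r}$;
\item two $\nu$-steps from $\mc N$ and the map $t\mapsto a^*(t-h)+h$, arriving at $Y$.
\end{itemize}
By \eqref{eq:tv} and the choice of parameters, $\|\law(Y)-\lambda\|_{\TV}\le1/4$. By \eqref{eq:hit}, with probability at least $1/2$ some $M\in\mc K$ divides $Y$. So we can fix $M=p^k\in\mc K$, with $W=W(M)$, such that
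\begin{equation}\label{eq:MY}
\PP(M\mid Y)\ge W/(5V_0).
\end{equation}
Since $p>p_0(y)$, the prime $p$ divides no value of $ha^*(a^*-1)$. Let $\psi_j$ be the law of $X_j$ modulo $M$. Each step acts on $\Z/M\Z$ as a random permutation, so $\|\psi_j\|$ is non-increasing.

We first bound $\|\psi_0\|$ from above. The event $p\nmid X$ contributes at most $\kappa_c(M)^{1/2}$ to it. The event $p\mid X$ has probability $o(1)$. On this event $cX-h$ is a unit modulo $M$, so its contribution is $o(\kappa_a(M)^{1/2})=o(W^{1/2})$. Hence
$$\|\psi_0\|^2\le4K_0W.$$

In the other direction, $M\mid Y$ holds exactly when $cX_{2r}\equiv h(1-1/a^*)\bmod M$, where now $c$ comes from the last two $\nu$-steps. The right-hand side is a unit. By the Cauchy--Schwarz inequality, $\PP(M\mid Y)\le\|\psi_{2r}\|\kappa_c(M)^{1/2}$. With \eqref{eq:coll} and \eqref{eq:MY} this gives
\begin{equation}\label{eq:lower}
\|\psi_{2r}\|^2\ge\frac{W}{25V_0^2K_0}.
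\end{equation}
By the choice of $r$, there is therefore $j<r$ with $\|\psi_{2j+2}\|^2\ge(1-10^{-5})\|\psi_{2j}\|^2$.

\medskip
\textbf{Step 3: approximate invariance.}
Write $\psi^-,\psi,\psi^+$ for $\psi_{2j},\psi_{2j+1},\psi_{2j+2}$. The maps $D_\alpha:t\mapsto\alpha(t-h)+h$ and $E_\beta:t\mapsto\beta t$ act unitarily on functions on $\Z/M\Z$. Since $\psi=\E D_a\psi^-$ and $\psi^+=\E E_b\psi$, we have
$$\E\|D_a\psi^--\psi\|^2+\E\|E_b\psi-\psi^+\|^2=\|\psi^-\|^2-\|\psi^+\|^2\le10^{-5}\|\psi^-\|^2.$$
Put $\delta=\|\psi^-\|/100$. By Markov's inequality there are sets $\mc A$ and $\mc B$ of values of $a$ and $b$, each of probability at least $1/2$, on which the two norms on the left are at most $\delta/2$.

For an invertible affine map $g$, let $d(g)=\|g\psi-\psi\|$. Then $d(gg')\le d(g)+d(g')$ and $d(g^{-1})=d(g)$. Moreover $d(D_{a/a_0})\le\delta$ for $a,a_0\in\mc A$, and $d(E_{b/b_0})\le\delta$ for $b,b_0\in\mc B$.

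By \eqref{eq:coll} and the Cauchy--Schwarz inequality, each of $\mc A$ and $\mc B$ meets $\gg1/W$ classes modulo $M^\flat$. Recall that $W=o(1)$. So there is $\beta\not\equiv1\bmod M^\flat$ with $d(E_\beta)\le\delta$. There is also a set $T$ of integers, pairwise incongruent modulo $M^\flat$, such that
$$|T|\gg1/W\qquad\text{and}\qquad d(D_\alpha)\le\delta\quad(\alpha\in T).$$

Put $u=h(\beta-1)$. The commutator $E_\beta D_\alpha E_\beta^{-1}D_\alpha^{-1}$ is translation by $u(1-\alpha)$, and has $d\le4\delta$. Hence translation by $ue$ has $d\le8\delta$ for $e\in T-T$. Conjugating by $D_\alpha$, we find that translation by $ue\alpha$ has $d\le10\delta$. It follows that
\begin{equation}\label{eq:trans}
u\big(e_1\alpha+(e_1+e_2)\alpha'\big)\in\Sigma\qquad(e_1,e_2\in T-T,\ \alpha,\alpha'\in T),
\end{equation}
where $\Sigma\subset\Z/M\Z$ is the set of $s$ such that translation by $s$ has $d\le30\delta$.

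Since $30\delta\le\|\psi\|$, each $s\in\Sigma$ satisfies $\sum_t\psi(t)\psi(t+s)\ge\|\psi\|^2/2$. These inner products are non-negative and sum to $1$ over all $s$. By \eqref{eq:lower},
$$|\Sigma|\le2/\|\psi\|^2\ll1/W.$$
In particular, $|\Sigma|<|T|^2$ when $y$ is large.

\medskip
\textbf{Step 4: the sum--product argument.}
Let $v=\lceil k/6\rceil-1<k/6$. The $p$-adic valuations of $u$ and of the non-zero elements of $T-T$ are at most $v$. Consider the set of rational numbers
$$\mc R=\{e_2/e_1:\ e_1,e_2\in T-T,\ e_1\ne0\}.$$
Let $\xi=e_2/e_1\in\mc R$. As $|\Sigma|<|T|^2$, two different pairs $(\alpha,\alpha')$ give the same element in \eqref{eq:trans}. Subtracting, we obtain $e_3,e_4\in T-T$, not both zero, with
$$v_p\big(e_3+(1+\xi)e_4\big)\ge k-2v.$$
If $e_4=0$, then $v_p(e_3)>v$, which forces $e_3=0$. So $e_4\ne0$, and $\xi'=-e_3/e_4\in\mc R$ satisfies
$$v_p(\xi+1-\xi')\ge k-3v\ge k/2.$$

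Start from $0\in\mc R$ and iterate, using the ultrametric inequality. For each integer $n\ge0$ we find $\xi_n\in\mc R$ with $v_p(n-\xi_n)\ge k/2$. The $\xi_n$ with $0\le n<p^{\lceil k/2\rceil}$ are distinct. Therefore
$$|T|^4\ge|\mc R|\ge M^{1/2}.$$
Finally, the elements $u(1-\alpha)$ of $\Sigma$, for $\alpha\in T$, are distinct because $2v<k$. Thus $M^{1/8}\le|T|\le|\Sigma|\ll1/W$, and so $\tau\le W\ll y^{-1/8}$.
\end{proof}

\section{Rigidity of Euler measures}\label{sec:rigid}

\begin{theorem}[Rigidity]\label{thm:rigid}
Under \textup{(H)} and \textup{(L)}, the functions $nw(n)$ and $nw'(n)$ are tame.
\end{theorem}

The main point is that the weights cannot avoid the primes of any progression.

\begin{lemma}\label{le:AP}
Assume \textup{(H)} and \textup{(L)}. There is an integer $K$ such that, for every reduced class $s\bmod q$,
$$\sum_{\ell\equiv s\bmod q}\ \sum_{1\le k\le K}w'(\ell^k)=\infty.$$
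\end{lemma}

\begin{proof}
Let $A,\eta,v$ be as in (L), and put
$$\theta=\eta/5,\qquad K=\lceil A/\theta\rceil,\qquad D=K+K^2,\qquad\beta=\frac{\log2}{\varphi(q)},\qquad c_0=\frac{\beta^2}{\beta+2D}.$$
Let $\e$ be small in terms of $c_0$ and $v$, adopt the setting of Section~\ref{sec:steps}, and let $y\to\infty$ through the values given by (L).

There are $O(y^{\eta/2}\log y)$ prime powers $p^k\le y^A$ with $p\le y^{\eta/2}$. So we can choose usable sets $\mc S$ and $\mc S'$ in $(y,y^A]$, for $\mu$ and $\nu$, of weight $v+o(1)$, whose elements have weight at most $y^{-\eta}$ and are powers of primes exceeding $y^{\eta/2}$. Let $a$ and $b$ be their multipliers.

A \emph{round} consists of a $\mu$-step from $\mc S$ followed by a $\nu$-step from $\mc S'$. Starting from $X\sim\lambda$, apply three rounds and then two more $\mu$-steps, arriving at $Y$.

\medskip
\textbf{Step 1: the law of $Y$ is dominated by $\lambda$.}
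Apply \eqref{eq:dom} to the eight steps, with parameters $R_1,\ldots,R_8$. The error at the $i$th step is multiplied by $R_1\cdots R_{i-1}$. Choose each $R_i$ large in terms of $c_0$, $v$ and its predecessors, and then take $\e$ small. We obtain
\begin{equation}\label{eq:domY}
\PP(Y\in E)\le R_1\cdots R_8\,\lambda(E)+c_0/2+o(1),
\end{equation}
uniformly in $E$.

\medskip
\textbf{Step 2: equidistribution modulo most primes.}
Let $\mc L$ be the set of primes $\ell\equiv s\bmod q$ in $(y^\theta,y^{2\theta}]$, so that $\sum_{\ell\in\mc L}1/\ell=\beta+o(1)$. The numbers $a$, $b$ and $h$ are units modulo these primes. Let $\mc D$ consist of the primes of $\mc L$ and the products of two distinct primes of $\mc L$. Since $|\mc D|\le y^{4\theta}=o(y^\eta)$, Lemma~\ref{le:sieve} gives
\begin{equation}\label{eq:sumcoll}
\sum_{m\in\mc D}\kappa_a(m)\le D+o(1),\qquad\sum_{m\in\mc D}\kappa_b(m)\le D+o(1).
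\end{equation}
Remove from $\mc L$ the primes for which $\kappa_a(\ell)$ or $\kappa_b(\ell)$ exceeds $\ell^{-9/10}$. By \eqref{eq:sumcoll}, their reciprocals have sum $O(y^{-\theta/10})$.

Let $\ell\in\mc L$. A round acts on $\Z/\ell\Z$ by the affine map $g$ with slope $ab$ and $g(h)=bh$, and this map determines $a$ and $b$ modulo $\ell$. Let $\mc T$ be the expectation of the permutation matrix of $g$. If $g'$ is an independent copy of $g$, the squared Hilbert--Schmidt norm of $\mc T$ is
$$\E|\{t:g(t)=g'(t)\}|\le1+\ell\,\PP(g=g')=1+\ell\kappa_a(\ell)\kappa_b(\ell)\le1+\ell^{-4/5}.$$
The operator $\mc T$ fixes the constants and preserves their orthogonal complement. So it has norm at most $\ell^{-2/5}$ on that complement. After three rounds, the law modulo $\ell$ is thus within $\ell^{-6/5}$ of uniform in the norm $\|\cdot\|$, and further steps do not increase this distance. Hence
\begin{equation}\label{eq:first}
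\PP(\ell\mid Y)=(1+o(1))/\ell.
\end{equation}

\medskip
\textbf{Step 3: conclusion.}
Write $Y=aa'(X'-h)+h$, where $a,a'$ are the last two multipliers. If $(m,h)=1$, then given $X'$ the condition $m\mid Y$ restricts $aa'$ to at most one reduced class modulo $m$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:second}
\PP(m\mid Y)\le\kappa_a(m).
\end{equation}
Let $\omega$ be the number of primes of $\mc L$ dividing $Y$. From \eqref{eq:sumcoll}--\eqref{eq:second} we get $\E\omega=\beta+o(1)$ and $\E\omega^2\le\beta+2D+o(1)$. Therefore $\PP(\omega\ge1)\ge c_0-o(1)$.

Since $\ell^K>y^A$, Lemma~\ref{le:sieve} and \eqref{eq:second} also give $\PP(\ell^K\mid Y)\ll y^{-\eta}$, and this sums to $o(1)$ over $\ell\in\mc L$. Consequently the event
$$E=\{t:\ell^k\edv t\text{ for some }\ell\in\mc L\text{ and }1\le k\le K\}$$
satisfies $\PP(Y\in E)\ge c_0-o(1)$. If the series in the lemma converged, we would have $\lambda(E)\le\nu(E)/\nu(C)=o(1)$. This contradicts \eqref{eq:domY}.
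\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
By symmetry, Lemma~\ref{le:AP} also holds for $w$. Let $u\in\Zh^\times$. Apply the lemma to the classes $u\bmod j!$ and use the pigeonhole principle. We find $k\le K$ such that
\begin{equation}\label{eq:uk}
\sum_{\ell\equiv u\bmod q}w(\ell^k)=\infty\qquad\text{for every }q.
\end{equation}
By Lemma~\ref{le:sym}(1), $u^k\in H_\mu$. Thus $H_\mu$ contains all $K!$th powers of units. Averaging over these, we get
$$\mu(\ell^2\mid x+h)\le K!/\varphi(\ell^2)\qquad(\ell\nmid2h).$$

So $(\mu+h)$-almost every point is divisible by $\ell^2$ for only finitely many $\ell$. By (H), this event has positive $\nu$-measure. The valuations are independent under $\nu$, so the Borel--Cantelli lemma gives $\sum_\ell\nu(\ell^2\mid x)<\infty$. By Lemma~\ref{le:Zp} and symmetry,
\begin{equation}\label{eq:powers}
\sum_\ell\sum_{k\ge2}\big(w(\ell^k)+w'(\ell^k)\big)<\infty.
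\end{equation}

It follows that $k=1$ in \eqref{eq:uk}, and so $H_\mu=\Zh^\times$. Together with the independence of the valuations, this shows that $\mu$ is a product measure on $\prod_\ell\Z_\ell$.

Put $m_\ell=1-1/Z_\ell$ and $m_\ell'=1-1/Z_\ell'$. The events $\ell\mid t$, for $\ell\nmid h$, are independent under both $\mu+h$ and $\nu$. Their probabilities are $(1-m_\ell)/(\ell-1)$ and $m'_\ell$ respectively. By Kakutani's theorem~\cite{Kak}, two Bernoulli product measures with parameters $a_\ell$ and $b_\ell$ are singular unless $\sum_\ell(\sqrt{a_\ell}-\sqrt{b_\ell})^2<\infty$. Hence
\begin{equation}\label{eq:kak}
\sum_\ell\Big(\sqrt{m'_\ell}-\sqrt{\frac{1-m_\ell}{\ell-1}}\Big)^2<\infty,
\end{equation}
and the same holds with $m$ and $m'$ exchanged. In particular, $\sum_\ell m_\ell^2$ and $\sum_\ell(m'_\ell)^2$ converge. Now
$$\Big(\sqrt{\frac{1-m_\ell}{\ell-1}}-\frac1{\sqrt\ell}\Big)^2\ll m_\ell^2+\frac1{\ell^2},\qquad\Big(\sqrt{m_\ell'}-\sqrt{w'(\ell)}\Big)^2\ll(m'_\ell)^2+\sum_{k\ge2}w'(\ell^k).$$
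Both bounds are summable, so \eqref{eq:kak} gives $\sum_\ell(\sqrt{w'(\ell)}-\ell^{-1/2})^2<\infty$. With \eqref{eq:powers}, this says that $nw'(n)$ is tame. By symmetry, so is $nw(n)$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:disjoint} and~\ref{thm:semigroup}}\label{sec:disjoint}

Let $w$ be a weight such that $Z(\delta)=\sum_nw(n)n^{-\delta}$ is finite for all $\delta>0$. Let $\mu_\delta$ be the probability measure on $\N\subset\Zh$ giving mass $w(n)n^{-\delta}/Z(\delta)$ to $n$. For $P=p^k$ and clopen $E\subset\{p\nmid x\}$, we have $\mu_\delta(PE)=w(P)P^{-\delta}\mu_\delta(E)$. Also $\mu_\delta(p\nmid x)\to1/Z_p$ as $\delta\to0$. Hence every weak limit of $\mu_\delta$ as $\delta\to0$ is an Euler measure with weight $w$.

Define $Z'(\delta)$ and $\nu_\delta$ in the same way from $w'$. Suppose that $\mu_{\delta_j}\to\mu$ and $\nu_{\delta_j}\to\nu$. If $\mu+h$ and $\nu$ are singular, then approximation by clopen sets gives
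\begin{equation}\label{eq:sing}
\inf_Q\sum_{C\bmod Q}\min(\mu(C),\nu(C+h))=0.
\end{equation}
Consequently, (H) holds whenever
\begin{equation}\label{eq:overlap}
\sum_n\min(\mu_{\delta_j}(n),\nu_{\delta_j}(n+h))\gg1.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:semigroup}]
Take $w(n)=w'(n)=1_S(n)n^{-\alpha}$. By \eqref{eq:semigroup}, this is a weight and (L) holds with $A=2$ and $\eta=\alpha$. If the conclusion fails, then \eqref{eq:overlap} holds along some sequence $\delta_j\to0$, and we may assume that the measures converge. By Theorem~\ref{thm:rigid}, $nw(n)$ is tame. This is impossible, since $\sum_{p\notin\mc P}1/p=\infty$.
\end{proof}

For Theorem~\ref{thm:disjoint} we have to extract condition (F) from the mean value bound.

\begin{lemma}\label{le:fat}
Let $F,G\in\mc M^1$ be non-negative, and put $w(n)=F(n)/n$ and $w'(n)=G(n)/n$. Let $\delta_j\to0$ be such that $Z(\delta_j),Z'(\delta_j)\gg1/\delta_j$. Suppose that $\mu_{\delta_j}$ and $\nu_{\delta_j}$ converge to measures $\mu$ and $\nu$, with $\mu+h$ and $\nu$ not singular. Then $F$ and $G$ are tame.
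\end{lemma}

\begin{proof}
The functions $w,w'$ are weights, so (H) holds. By Proposition~\ref{prop:heavy} and Theorem~\ref{thm:rigid}, it suffices to verify (F).

Write $\delta=\delta_j$, let $n\sim\mu_\delta$, and put $T=\delta\log n$. The bound $\sum_{n\le x}F(n)\ll x$ gives $\PP(e^i\le n<e^{i+1})\ll\delta e^{-i\delta}$ for $i\ge0$. Hence
$$\E T\ll1\qquad\text{and}\qquad\PP(T\in I)\ll|I|+\delta\quad\text{for every interval }I.$$
On the other hand, $T$ is the sum of the independent variables $T_p=\delta v_p(n)\log p$.

Fix $B\ge2$, put $y=\exp(1/(B\delta))$, and let $U$ be the weight of the prime powers in $(y,y^{B^2}]$. The events $1/B<T_p\le B$ have probabilities summing to at most $U$. By Lemma~\ref{le:Zp}, each has probability at most $1/2$ when $j$ is large. So with probability at least $e^{-2U}$ none of them occurs.

If none occurs and $T\le B$, then $T$ equals $T'=\sum_pT_p1_{T_p\le1/B}$. The variance of $T'$ is at most $\E T/B$. Therefore
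$$e^{-2U}\le\PP(T>B)+\PP(|T'-\E T'|>B^{-1/3})+\PP(|T-\E T'|\le B^{-1/3})\ll B^{-1/3}+\delta.$$
Thus $U\ge\frac16\log B-O(1)$ for all large $j$, with an implied constant independent of $B$. The same holds for $w'$, with the same $y$. This gives (F).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:disjoint}]
Suppose that the first sum is $\gg\log x_j$ along a sequence $x_j\to\infty$, and put $\delta_j=1/\log x_j$. Then
$$\sum_n\min(F(n),G(n+h))(n+h)^{-1-\delta_j}\gg1/\delta_j.$$
By partial summation, $Z(\delta),Z'(\delta)\ll1/\delta$. It follows that $Z(\delta_j),Z'(\delta_j)\asymp1/\delta_j$ and that \eqref{eq:overlap} holds. After passing to a subsequence, Lemma~\ref{le:fat} shows that $F$ and $G$ are tame, a contradiction.

Now suppose that $F$ and $G$ have mean values in all residue classes. We may assume that their overall mean values $c_F,c_G$ are positive, since otherwise the claim is trivial. By partial summation, $Z(\delta),Z'(\delta)\asymp1/\delta$, and $\mu_\delta$ and $\nu_\delta$ converge to measures $\mu$ and $\nu$. Moreover, for every residue class $C$,
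$$\frac1x\sum_{\substack{n\le x\\n\in C}}F(n)\to c_F\mu(C),\qquad\frac1x\sum_{\substack{n\le x\\n\in C}}G(n+h)\to c_G\nu(C+h).$$
By Lemma~\ref{le:fat}, $\mu+h$ and $\nu$ are singular. Splitting $\sum_{n\le x}\min(F(n),G(n+h))$ into residue classes and applying \eqref{eq:sing} completes the proof.
\end{proof}

\section{Proofs of the correlation results}\label{sec:corr}

\subsection{Tame functions}

Given $f$, let $f^*$ be the completely multiplicative function with $f^*(p)=f(p)/|f(p)|$, where $f^*(p)=1$ if $f(p)=0$. The following approximation uses standard arguments from the theory of mean values (compare \cite{Ell80,Ind}).

\begin{lemma}\label{le:approx}
Let $f\in\mc M^\alpha$, and suppose that $F=|f|^\alpha$ is tame. Then $\D_*(f,f^*;\infty)<\infty$. Moreover, for every $\e>0$ there are a bounded function $b(x)$ and a function $g$ with
$$\limsup_{x\to\infty}\frac1x\sum_{n\le x}|f(n)-b(x)g(n)|^\alpha\le\e,$$
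where $g$ is a finite linear combination of $\D$-valued multiplicative functions, each equal to $f^*$ at all large primes.
\end{lemma}

\begin{proof}
Call a prime \emph{good} if $|F(p)-1|\le1/2$. Let $\mc E$ be the set of all prime powers other than the good primes. Tameness gives
$$\sum_{P\in\mc E}\frac{1+F(P)}P<\infty,\qquad\sum_{p\text{ good}}\frac{(F(p)-1)^2}p<\infty,$$
and the first claim follows.

Put $c(x)=\exp\big(\sum_{p\le x,\ p\text{ good}}(F(p)-1)/p\big)$. Comparing with the Euler product, we have
$$c(x)\log x\ll\sum_nF(n)n^{-1-1/\log x}\ll\log x,$$
so $c(x)\ll1$. For $2\le y\le\infty$, let $g_y$ be the multiplicative function equal to $f$ on prime powers up to $y$, and to $f^*$ on the others. Thus $g_\infty=f$.

We first check uniform integrability. Let $e(n)$ be the product of the $P\in\mc E$ with $P\edv n$. Put $J(e)=\prod_{P\edv e}\max(1,F(P))$, so that $\sum_eJ(e)/e<\infty$ as $e$ ranges over the possible values of $e(n)$. We have
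$$|g_y(n)|^\alpha\le J(e(n))\,G_y(n/e(n)),$$
where $G_y$ is the multiplicative function equal to $F$ at good primes up to $y$ and to $1$ at all other prime powers. The standard upper bound for non-negative multiplicative functions \cite[Theorem III.3.5]{Ten} gives
$$\sum_{n\le x}G_y(n)^i\ll x\,c(\min(x,y))^i\qquad(i=1,2).$$
Now consider $F$, and the functions $|g_y|^\alpha/c(y)$ for finite $y$, on $[1,x]$ as $x\to\infty$. The integers with $e(n)>R$ contribute $O(\sum_{e>R}J(e)/e)+o(1)$ to their means. The remaining integers contribute $O_R(1)$ to their mean squares. The implied constants do not depend on $y$, so these functions are uniformly integrable in the limit $x\to\infty$, uniformly in $y$.

Let $A_y(n)$ be the sum of $\log F(p)$ over the good primes $p>y$ with $p\edv n$. Outside a set of upper density at most $\sum_{P\in\mc E,\,P>y}1/P$, we have
$$f(n)=g_y(n)\exp(A_y(n)/\alpha).$$
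Put $B_y(x)=\sum_{y<p\le x,\ p\text{ good}}(1-1/p)(\log F(p))/p$. The Tur\'an--Kubilius inequality gives
$$\frac1x\sum_{n\le x}|A_y(n)-B_y(x)|^2\ll\sum_{p>y,\ p\text{ good}}\frac{(F(p)-1)^2}{p}=o_{y\to\infty}(1).$$
Let $b_y(x)=\exp(B_y(x)/\alpha)$. For $x\ge y$ we have $b_y(x)^\alpha\ll c(x)/c(y)\ll1/c(y)$. We have shown that $f(n)=(1+o_{y\to\infty}(1))b_y(x)g_y(n)$ for all but a proportion $o_{y\to\infty}(1)$ of $n\le x$. By uniform integrability, the required estimate holds with $b=b_y$ and $g=g_y$ once $y$ is large.

Finally, for $p\le y$ and large $B$, the local factor of $g_y$ at $p$ can be written as
$$(1,g_y(p),g_y(p^2),\ldots)=B\,(1,g_y(p)/B,g_y(p^2)/B,\ldots)+(1-B)(1,0,0,\ldots).$$
Expanding over the primes $p\le y$ expresses $g_y$ as a linear combination of the required form.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:higher}]
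(1) Put $F_j=|f_j|^{\alpha_j}$ and $\theta_j=1/\alpha_j$. After relabelling, $F_1$ is not tame. Let $\theta=\min(\theta_1,\theta_2)$. For $s,t\ge0$ we have
\begin{equation}\label{eq:holder}
s^{\theta_1}t^{\theta_2}\le\min(s,t)^\theta(s+t)^{\theta_1+\theta_2-\theta}.
\end{equation}
Apply this with $s=F_1(n+h_1)$ and $t=F_2(n+h_2)$. By H\"older's inequality and Theorem~\ref{thm:disjoint},
$$\E^{\log}_{N\le x}\frac1N\sum_{n\le N}\prod_{j=1}^k|f_j(n+h_j)|\ll\frac1{\log x}\sum_{n\le x}\frac1n\prod_{j=1}^kF_j(n+h_j)^{\theta_j}=o(1).$$
Markov's inequality and a diagonal argument over the countably many tuples of shifts give the set $\mc X$.

(2) Apply Lemma~\ref{le:approx} to each $f_j$, and use H\"older's inequality. Up to an error whose limit superior is as small as we please, \eqref{eq:corr} becomes a finite linear combination of correlations of $\D$-valued multiplicative functions, with coefficients bounded in $x$. In each of these correlations the first function agrees with $f_1^*$ at all large primes. It is therefore uniformly non-pretentious, by the triangle inequality for $\D_*$. By assumption, each of these correlations tends to $0$.
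\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $|f_1|^2$ and $|f_2|^2$ are not both tame. Then Theorem~\ref{thm:higher}(1) provides a set $\mc X$ with $\delta_{\log}(\mc X)=1$. If both functions have mean values in all residue classes, then \eqref{eq:holder} and the second part of Theorem~\ref{thm:disjoint} allow us to take $\mc X=\N$.

Now suppose that both are tame. If $f_1$ is uniformly non-pretentious, then Theorem~\ref{thm:higher}(2) and Theorem A(2) allow us to take $\mc X=\N$.

In general, $f_1^*$ is non-pretentious by Lemma~\ref{le:approx}. Let $(x_j)$ be the sequence given by Lemma~\ref{le:KMT} for $g=f_1^*$. That lemma applies to every bounded correlation arising in the proof of Theorem~\ref{thm:higher}(2). Hence, for all distinct $h_1,h_2$,
$$\E^{\log}_{N\le x_j}\Big|\frac1N\sum_{n\le N}f_1(n+h_1)f_2(n+h_2)\Big|\to0.$$
Pass to a subsequence along which $\log x_{j-1}=o(\log x_j)$ and these averages, summed over distinct $h_1,h_2\le j$, are at most $1/j^2$. Let $\mc X$ be the union over $j$ of the sets of $N\in(x_{j-1},x_j]$ at which all correlations with distinct shifts $h_1,h_2\le j$ have modulus at most $1/j$. By Markov's inequality, $\delta^+_{\log}(\mc X)=1$.
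\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:example}]
By Zhang's theorem~\cite{Zha}, there is $h\ge1$ such that $p$ and $p+h$ are both prime infinitely often. Choose such primes $p_j$ with $p_{j+1}>2\prod_{i\le j}(p_i+h)$. Put $f_1(p_j)=\sqrt{p_j}$ and $f_2(p_j+h)=\sqrt{p_j+h}$, and let both functions vanish at all other prime powers.

In the support of either function, consecutive elements have ratio at least $2$. So $\sum_{n\le x}f_i(n)^2\le2x$, and $f_i\in\mc M^2$. Both functions are uniformly non-pretentious, because they vanish at almost all primes. With $h_1=1$, $h_2=1+h$ and $x=p_j$, the term $n=p_j-1$ alone contributes at least $1$ to \eqref{eq:corr}, and all other terms are non-negative.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exp}]
Let $\mc X$ be given by Theorem~\ref{thm:main} for the pair $f,\overline f$. Only $O(\sqrt x)$ integers $n\le x$ satisfy $|f(n)|^2>\sqrt n$. Remove from $\mc X$ every $x$ lying within $\log x$ of such an integer; this is a set of density $0$.

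For the remaining $x$ and fixed $h\ge1$, the sum $\sum_{n\le x-h}f(n+h)\overline{f(n)}$ differs by $O_h(\sqrt x)$ from $\sum_{n\le x}f(n+h+1)\overline{f(n+1)}$, and so it is $o(x)$. Thus the Fourier coefficients of our measures tend to $0$ at every non-zero frequency.
\end{proof}

\end{document}
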